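\documentclass[11pt,a4paper]{article}

\usepackage{amsmath,amsthm,amssymb}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Mbar}{\overline{M}}
\newcommand{\NE}{\operatorname{NE}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Fr}{\operatorname{Fr}}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}

\title{A characterization of products of projective spaces\\ in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $X$ be a smooth projective variety of dimension $n$ over an algebraically closed field of any characteristic, and let $R_1,\dots,R_r$ be linearly independent extremal rays of fiber type, of lengths $m_1+1,\dots,m_r+1$. Suppose that $m_1+\dots+m_r=n$. We prove that $X\simeq\PP^{m_1}\times\dots\times\PP^{m_r}$. We assume neither separability of the families of rational curves nor the existence of the contractions.
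\end{abstract}

\section{Introduction}

By Mori's cone theorem \cite{Mo}, every $K_X$-negative extremal ray $R$ of a smooth projective $n$-fold $X$ contains a rational curve. The least anticanonical degree $\ell(R)$ of such a curve is called the length of $R$, and it is at most $n+1$. Over $\C$, the extreme cases are well understood. Cho, Miyaoka and Shepherd-Barron proved the conjecture of Mori and Mukai that only $\PP^n$ has a ray of length $n+1$ (\cite{CMS}, see also \cite{Ke}). For several rays of fiber type, Wi\'sniewski's results \cite{Wi} give $\sum(\ell(R_i)-1)\leq n$. Equality holds only for products of projective spaces, by a theorem of Occhetta (\cite{Oc}; see \cite{Fu} for the formulation with lengths). Occhetta's theorem is also the last step in the recent proof of the generalized Mukai conjecture over $\C$ (\cite{OAI}). Since the cone theorem holds in every characteristic, one is led to ask:

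\medskip

{\it Problem.} Do the lengths of the extremal rays characterize products of projective spaces in positive characteristic?

\medskip

For a single factor, Kachi and Koll\'ar \cite{KK} characterized $\PP^n$ in any characteristic under the additional hypothesis $(-K_X)^n\geq(n+1)^n$; see \cite{FS} for toric varieties. Two tools of the complex proofs are missing in characteristic $p$. The contraction theorem is not available, and rational curves through a general point need not be free. Even when a contraction exists, all of its fibers may be non-reduced.

We therefore define everything in terms of curves. By an extremal ray we always mean a $K_X$-negative one, and we say that it is {\it of fiber type} if it contains the class of a covering family of rational curves. Section \ref{example} describes the inseparable behavior that has to be excluded. In Section \ref{proof} we answer the Problem:

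\begin{theo}\label{main}
Let $X$ be a smooth projective variety of dimension $n$ over an algebraically closed field. Let $R_1,\dots,R_r$ be linearly independent extremal rays of fiber type, and put $m_i:=\ell(R_i)-1$. Then $\sum m_i\leq n$. If equality holds, then
$$
X\simeq\PP^{m_1}\times\dots\times\PP^{m_r}.
$$
\end{theo}

Section \ref{related} gives consequences for the equality case of the generalized Mukai conjecture.

The inequality comes from a standard dimension count (\cite{Wi}, \cite{BCDD}, \cite{Oc}). We write it out to make clear that it does not depend on the characteristic. A family of rational curves means an irreducible component $W$ of the space of rational curves on $X$. A covering family is {\it locally unsplit} if its members through a general point form a proper family. It is {\it quasi-unsplit} if all components of all its degenerations have class in $\R[W]$. For $Y\subset X$, we denote by $N_1(Y,X)$ and $\NE(Y,X)$ the subspace and the cone of $N_1(X)$ spanned by the curves of $Y$.

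\begin{lem}\label{chain}
Let $W_1,\dots,W_r$ be locally unsplit and quasi-unsplit covering families with linearly independent classes, and put $d_i:=-K_X\cdot W_i-1$.
\begin{itemize}
\item[(a)] If $Y\subset X$ is a subvariety and $N_1(Y,X)\cap\sum\R[W_i]=0$, then $\dim Y+\sum d_i\leq n$.
\item[(b)] If $\sum d_i=n$, then $\overline{\NE}(X)=\sum\R^{+}[W_i]$.
\end{itemize}
\end{lem}

\begin{proof}
On a family of genus zero nodal curves, a line bundle of degree zero on all components of all fibers comes from the base. Consequently:
\begin{itemize}
\item[($\dagger$)] if all fiber components of a family of genus zero stable maps over a complete curve have class in $\R\gamma$, then the images of any two sections differ in $N_1(X)$ by an element of $\R\gamma$.
\end{itemize}

Let $\Gamma_i\subset X\times X$ be the closure of the set of pairs of points lying on a member of $W_i$. It is irreducible and contains the diagonal. By bend-and-break, $\dim\Gamma_i\geq n+d_i$ (\cite{Ko}, IV.2.6). By ($\dagger$), every curve $C\subset\Gamma_i$ satisfies $p_{2*}C-p_{1*}C\in\R[W_i]$.

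Suppose that $[W_i]\notin N_1(Y,X)$, and take a component $\Gamma'$ of $\Gamma_i\cap(Y\times X)$. Since $X$ is smooth, $\dim\Gamma'\geq\dim Y+d_i$. The projection $p_2$ contracts no curve of $\Gamma'$. So $Y':=p_2(\Gamma')$ satisfies
$$
\dim Y'\geq\dim Y+d_i,\qquad \NE(Y',X)\subset\NE(Y,X)+\R[W_i].
$$
Using the $r$ families in turn proves (a). For (b), start from a point and use $W_i$ first. The process ends with $X$. Hence every curve of $X$ is a linear combination of the $[W_j]$ in which the coefficient of $[W_i]$ is non-negative, and $i$ is arbitrary.
\end{proof}

We write $\Mbar_{0,s}(X,\gamma)$ for the stack of $s$-pointed genus zero stable maps of numerical class $\gamma$. In any characteristic it is proper, with finite diagonal and projective coarse moduli space (\cite{AO}), and it has a finite cover by a scheme (\cite{EHKV}, Theorem 2.7). Its dimension at every point is at least $-K_X\cdot\gamma+n+s-3$.

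\section{An example}\label{example}

The following well-known variety shows that the reduced fibers of a contraction do not determine the length.

\medskip

{\bf Example.} Let the characteristic be $p>0$, let $d\geq p$, and put
$$
X:=\Big\{\sum x_iy_i^{p}=0\Big\}\subset\PP^d\times\PP^d .
$$
Then $X$ is smooth and $-K_X=\OO(d,d+1-p)$ is ample. The second projection is a $\PP^{d-1}$-bundle, and its ray has length $d$. Every fiber of the first projection is a hyperplane with multiplicity $p$, and its ray has length $d+1-p$. A line $\ell$ in such a hyperplane is not free: otherwise its deformations through a fixed point would have dimension $d-1-p$, whereas they have dimension $d-2$.

The loss of $p-1$ in the length can be located as follows. The reduced fibers form the $\PP^{d-1}$-bundle $\cP:=\{\sum u_iy_i=0\}$, and the morphism
$$
\varphi:\cP\to X,\qquad (u,y)\mapsto(u^p,y)
$$
is bijective. The kernel $F$ of $d\varphi$ restricts to $\OO^{\oplus d-2}\oplus\OO(-1)$ on $\ell$, and
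$$
-\varphi^*K_X\cdot\ell=-K_{\cP}\cdot\ell+(p-1)\deg F_{|\ell}.
$$
In the situation of Theorem \ref{main} we shall construct a similar bundle $\cP$, and then show that maximal length forces $F=0$.

\section{Proof of Theorem \ref{main}}\label{proof}

We first fix one extremal ray $R$, of length $m+1$, which satisfies:
\begin{itemize}
\item[($*$)] every subvariety $Y\subset X$ with $\NE(Y,X)\subset R$ has dimension at most $m$.
\end{itemize}
In particular $m\geq1$. Let $\beta\in R$ be the class with $-K_X\cdot\beta=m+1$. A {\it minimal curve} is a morphism $\PP^1\to X$ of class $\beta$. It is birational onto its image, and it cannot degenerate. By bend-and-break, only finitely many minimal curves pass through two distinct points. A morphism $f:\PP^j\to X$ is called {\it linear} if it sends the class of a line to $\beta$. Such an $f$ is finite, it is birational on every line, and $j\leq m$ by ($*$).

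Our main tool produces a plane from two minimal curves. The idea of smoothing their union goes back to \cite{CMS}. Here we compare the resulting family with the family of plane conics through three points, which requires no freeness.

\begin{lem}\label{plane}
Let $u_1,u_2$ be minimal curves with different images such that $u_1(0)=u_2(0)$. Then there are a linear morphism $f:\PP^2\to X$ and two lines $L_1,L_2\subset\PP^2$, meeting at a point $o$, such that $(L_i,o,f_{|L_i})\simeq(\PP^1,0,u_i)$ for $i=1,2$.
\end{lem}

\begin{proof}
Put $x_3:=u_1(0)$. Take $x_1$ on $u_1$ but not on $u_2$. Then take $x_2$ on $u_2$ but on none of the minimal curves through $x_1$ and $x_3$. Let $M\subset\Mbar_{0,3}(X,2\beta)$ be the fiber of the evaluation map over $(x_1,x_2,x_3)$. Joining $u_1$ and $u_2$ by a contracted component which carries the third marking gives a point $\mu\in M$.

\medskip

{\it Step 1. A complete surface of stable maps.}
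The stable maps sending the third marking to $x_3$ form a space of dimension at least $2m+2$ at every point. By ($\dagger$) and ($*$), they sweep out a set of dimension at most $m$. Hence $\dim_\mu M\geq2$.

Since $R$ is extremal and $\beta$ is minimal, a member of $M$ has either one non-contracted component, or two which are minimal curves. In the second case each of the two carries a marking, because no minimal curve contains $x_1$, $x_2$ and $x_3$. As the $x_i$ are distinct, a contracted component can only occur between the two, and it then carries one marking. So every member of $M$ consists of a central component, which survives in the stabilization of the $3$-pointed curve, and at most two {\it tails}. Each tail is a minimal curve with exactly one marking.

The members with two tails are finite in number. A member with one tail is determined, up to finitely many choices, by the point where the tail is attached to the central minimal curve, for which there are finitely many choices. Thus the reducible members form a set of dimension at most $1$.

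Take a normal projective surface $S$ with a finite morphism $S\to M$ whose image contains $\mu$. Let $q:\cC\to S$ be the family, with sections $\sigma_i$ and evaluation $\Phi:\cC\to X$. Its general fiber is smooth. The stabilization $c:\cC\to S\times\PP^1$ sends $\sigma_i$ to a constant section $S\times\{t_i\}$. Let $D_i$ be the Cartier divisor on $S$ defined by the smoothing parameter of the node of the $i$-th tail. Then $c$ is the blow-up of the three disjoint subschemes $D_i\times\{t_i\}$, since this is so for the versal deformation of each fiber. Its exceptional divisors $E_i$ satisfy $\sigma_i^*E_j=\delta_{ij}D_i$. Moreover, $D_1\cap D_2\cap D_3=\varnothing$, and $D_1\cap D_2$ is finite and non-empty.

\medskip

{\it Step 2. Comparison with plane conics.}
Let $A$ be ample on $X$ and put $a:=A\cdot\beta$. The line bundle
$$
\Phi^*A\otimes\OO\big(a\textstyle\sum E_i\big)\otimes c^*\OO_{\PP^1}(-2a)
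$$
has degree zero on every component of every fiber of $q$. So it is the pull-back of a line bundle $\mathcal{L}$ on $S$. Restriction to $\sigma_i$ gives $\mathcal{L}\simeq\OO_S(aD_i)$ for each $i$. The three divisors $aD_i$ therefore define a morphism $S\to\PP^2$.

Replace $S$ by the normalization of a dominant component of its fiber product with the map $\PP^2\to\PP^2$ which raises the coordinates to the $a$-th power. We obtain $g:S\to\PP^2$ with $D_i=g^*\{s_i=0\}$, where $s_1,s_2,s_3$ are the coordinates. The fiber $D_1\cap D_2$ of $g$ is finite and non-empty, so $g$ is surjective.

Now $\cC=S\times_{\PP^2}\cC_0$, where $\cC_0$ is the blow-up of $\PP^2\times\PP^1$ along the curves $\{s_i=0\}\times\{t_i\}$. Let $\lambda_i$ be a linear form on $\PP^1$ vanishing at $t_i$. These three curves form the base scheme of
$$
(s_1\lambda_2\lambda_3:s_2\lambda_1\lambda_3:s_3\lambda_1\lambda_2).
$$
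So this formula defines a morphism $\Psi_0:\cC_0\to\PP^2$. The induced morphism $\Psi:\cC\to\PP^2$ satisfies $\Psi^*\OO(a)\simeq\Phi^*A$. Hence $\Phi$ factors through the Stein factorization
$$
\cC\longrightarrow Q\stackrel{h}{\longrightarrow}\PP^2
$$
of $\Psi$.

\medskip

{\it Step 3. The morphism $h$ is an isomorphism.}
Let $w=(w_1:w_2:w_3)$ be general. The fiber $\Psi_0^{-1}(w)$ projects bijectively onto the line $\Lambda_w$ parametrized by
$$
s(t)=(w_1\lambda_1(t):w_2\lambda_2(t):w_3\lambda_3(t)).
$$
So $\Psi^{-1}(w)$ is homeomorphic to $g^{-1}(\Lambda_w)$. The latter is connected, being the support of a nef and big divisor. Thus $h^{-1}(w)$ is a single point $w'$, and $Q$ is smooth there.

For $t\notin\{t_1,t_2,t_3\}$, the morphism $\Psi_0$ embeds $\{s(t)\}\times\PP^1$ as a conic through $w$ and the three coordinate points. Two general values of $t$ give distinct conics. They meet in four distinct points, so they are transversal at $w$. Since $g$ is surjective, both embeddings lift to $\cC$, and hence to $Q$. Therefore $dh$ is surjective at $w'$. It follows that $h$ is birational. As it is finite, it is an isomorphism.

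We have obtained $f:\PP^2\to X$ with $\Phi=f\circ\Psi$. Over a point of $S$ lying above $\mu$, the morphism $\Psi$ sends the central component to $o=(0:0:1)$, and maps the two tails isomorphically onto the coordinate lines through $o$. These are the required $L_1$ and $L_2$, and in particular $f$ is linear.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For each $i$, let $W_i$ be a covering family of least degree among those with class in $R_i$. It is quasi-unsplit because $R_i$ is extremal, and locally unsplit because its degree is minimal. Also $-K_X\cdot W_i-1\geq m_i$. Lemma \ref{chain}(a), applied to a point, gives $\sum m_i\leq n$.

Assume that equality holds. Then $-K_X\cdot W_i-1=m_i$ for all $i$, and Lemma \ref{chain} gives $\overline{\NE}(X)=\sum R_i$. Applied to the families $W_j$ with $j\notin I$, it also gives
\begin{equation}\label{bound}
N_1(Y,X)\subset\sum_{i\in I}\R[W_i]\quad\Longrightarrow\quad\dim Y\leq\sum_{i\in I}m_i .
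\end{equation}
In particular every $R_i$ satisfies ($*$). By Proposition \ref{bundle} below, $R_i$ is contracted by a smooth morphism $\pi_i:X\to Z_i$ with fibers $\PP^{m_i}$, where $Z_i$ is smooth and projective. Let $\beta_i$ be the class of a line in a fiber. It spans $\ker\pi_{i*}$, because a line bundle which is trivial on the fibers descends to $Z_i$.

We conclude by induction on $r$, along the lines of \cite{Oc}. If $r=1$, then $Z_1$ is a point and we are done. Let $r\geq2$ and write $Z:=Z_1$. The class $H$ defined by $H\cdot\beta_i=\delta_{1i}$ is nef. We claim that
\begin{equation}\label{relK}
-K_{X/Z}\equiv(m_1+1)H .
\end{equation}
Let $j\geq2$, let $G$ be a fiber of $\pi_j$, and let $\ell\subset G$ be a line. The variety $Y:=\pi_1^{-1}(\pi_1(G))$ has dimension $m_1+m_j$. By (\ref{bound}), the variety $\pi_j^{-1}(\pi_j(Y))$ has no larger dimension, so $\dim\pi_j(Y)=m_1$. The projective bundle $X\times_Z\ell$ over $\ell$ has dimension $m_1+1$ and maps finitely to $Y$. It is therefore covered by curves with class in $R_j$, and so $H$ is nef but not big on it.

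Write $X\times_Z\ell=\PP(\bigoplus\OO(a_k))$ with $\min a_k=0$. Since $H$ is nef and not ample, it is the tautological class. Since it is not big, all $a_k$ vanish. The section given by $\ell\subset X$ has $H$-degree zero, so it is a constant section. Hence $K_{X/Z}\cdot\ell=0$, which proves (\ref{relK}).

By (\ref{relK}), $-K_{X/Z}$ is nef. So $\pi_1$ becomes trivial over the normalization of any rational curve $C\subset Z$. A constant section gives a rational curve $C'\subset X$ with
$$
\pi_{1*}C'=C,\qquad H\cdot C'=0,\qquad K_X\cdot C'=K_Z\cdot C .
$$
The cone $\overline{\NE}(Z)$ is spanned by the independent rays $\pi_{1*}R_j$ ($j\geq2$), and these are extremal rays of fiber type. If $[C]\in\pi_{1*}R_j$, then $[C']\in R_j$. Since also $-K_Z\cdot\pi_{1*}\beta_j=m_j+1$, the length of $\pi_{1*}R_j$ is $m_j+1$. By induction, $Z\simeq\PP^{m_2}\times\dots\times\PP^{m_r}$.

The Brauer group of $Z$ is trivial, so $X=\PP(\mathcal{E})$ for a vector bundle $\mathcal{E}$. After a twist, $\mathcal{E}$ is trivial on every line in the direction of a factor. A vector bundle on a projective space which is trivial on all lines is trivial (\cite{OSS}, I.3.2.1; the proof is valid in any characteristic). Descending along one factor at a time, we find that $\mathcal{E}$ is trivial. Thus $X\simeq\PP^{m_1}\times Z$.
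\end{proof}

We now construct the morphisms used above. Over $\C$, where the contraction is known to exist, the next statement is due to H\"oring and Novelli \cite{HN}.

\begin{prop}\label{bundle}
Let $R$ be an extremal ray of length $m+1$ which satisfies $(*)$. Then there is a smooth morphism $\pi:X\to Z$ onto a smooth projective variety whose fibers are isomorphic to $\PP^m$, with lines of class $\beta$.
\end{prop}

\begin{proof}
Minimal curves have no automorphisms, even infinitesimal ones. So $U:=\Mbar_{0,1}(X,\beta)$ is a projective scheme. Let $e:U\to X$ be the evaluation, $U_z$ its fiber over $z$, and $\psi$ the cotangent line bundle at the marking.

By ($\dagger$) and ($*$), the minimal curves through $z$ sweep out a set of dimension at most $m$. By bend-and-break, $\dim U_z\leq m-1$. Hence $U$ has the expected dimension $n+m-1$, and is a local complete intersection (\cite{Ko}, II.1.7). As $X$ is smooth, $e$ is flat. Being proper, it is also surjective, and every $U_z$ is Cohen--Macaulay of pure dimension $m-1$.

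We call a linear morphism $\PP^m\to X$ a {\it leaf}.

\medskip

{\it Step 1. Every point lies on a leaf, and a leaf contains every minimal curve which meets it.}

Let $f:\PP^j\to X$ be linear, with image $G$. Suppose that a minimal curve meets $G$ and contains a point $x\notin G$. We show that $f$ extends to a linear morphism from $\PP^{j+1}$. For $j=1$ this is Lemma \ref{plane}, so let $j\geq2$.

Let $B$ be the reduced scheme of pairs consisting of a point $o\in\PP^j$ and a $2$-pointed minimal curve from $x$ to $f(o)$. It is non-empty and finite over $\PP^j$. Take $b\in B$ over $o$, and a line $L\subset\PP^j$ through $o$. Lemma \ref{plane} puts $f_{|L}$ and the curve $b$ in a plane. The lines of this plane through the first marked point of $b$ give a section $L\to B$ passing through $b$.

It follows that $B\to\PP^j$ is surjective. Let $B_0$ be a component of dimension $j$, and let $b\in B_0$ be general. All the sections through $b$ lie in $B_0$, so $B_0\to\PP^j$ is \'etale at $b$. By Bertini's theorem, the preimage in $B_0$ of a general line is irreducible, so it coincides with a section. Hence $B_0\to\PP^j$ is birational, and therefore an isomorphism.

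The universal curve over $B_0\simeq\PP^j$ is a $\PP^1$-bundle with two disjoint sections. One of them, $\sigma$, is contracted to $x$. The other, $\tau$, is mapped by $f$. An ample divisor $A$ of $X$ pulls back to $(A\cdot\beta)\tau$, so the normal bundle of $\tau$ is $\OO(1)$. Thus the bundle is the blow-up of $\PP^{j+1}$ at a point, with exceptional divisor $\sigma$. The map to $X$ descends to the desired extension of $f$.

Start from a minimal curve through $z$ and extend it as long as possible. The final image contains all minimal curves through $z$, so it has dimension $m$. A leaf admits no extension, by ($*$). This proves both assertions.

\medskip

{\it Step 2. Two leaves which meet differ by an automorphism of $\PP^m$. A leaf is generically injective, and it is injective over every $z$ for which $U_z$ is irreducible.}

Let $f$ be a leaf, let $o\in\PP^m$ and put $z:=f(o)$. The lines through $o$ define a morphism
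$$
\nu_o:\PP^{m-1}\to U_z,\qquad\nu_o^*\psi\simeq\OO(1).
$$
It is finite, and its degree onto its image divides $(\nu_o^*\psi)^{m-1}=1$. So $\nu_o$ is the normalization of a component of $(U_z)_{\rm red}$.

Suppose that $U_z$ is irreducible, and that $f'(o')=z$ for a leaf $f'$. Then $\nu_o$ and $\nu_{o'}$ are normalizations of the same variety. Pulling back the universal curve identifies the blow-ups of $\PP^m$ at $o$ and at $o'$. This gives $\alpha\in\PGL_{m+1}$ with $\alpha(o)=o'$ and $f=f'\circ\alpha$.

A non-scalar matrix has an invariant $2$-dimensional subspace on which it is non-scalar. Since $f$ is birational on every line, we deduce:
\begin{itemize}
\item[($\ddagger$)] $f$ is preserved by no non-trivial automorphism of $\PP^m$, and $df$ kills no non-zero vector field.
\end{itemize}
In particular, $f'=f$ implies $o'=o$.

If $m\geq2$, every $U_z$ is irreducible. Indeed, by Lemma \ref{plane}, two points of $U_z$ representing curves with different images lie on an irreducible curve in $U_z$, and this applies to general points of any two components. If $m=1$, two leaves which meet have the same image by Step 1, and each is the normalization of that image. This completes Step 2.

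\medskip

{\it Step 3. If $f$ is a leaf and $\ker df\subset T_{\PP^m}$ has non-negative degree, then $\ker df=0$.}

Put $K:=\ker df$, and suppose that its rank $s$ is positive. We have $s<m$ because $df\neq0$. Let $o\in\PP^m$ be an {\it arbitrary} point and $\ell$ a general line through $o$. By Step 2, the differential of $\nu_o$ at $[\ell]$,
$$
H^0(T_{\PP^m|\ell}(-o))/H^0(T_\ell(-o))\longrightarrow H^0(f^*T_{X|\ell}(-o))/H^0(T_\ell(-o)),
$$
is injective. Also, $df$ does not kill $T_\ell$. So the saturation $K_\ell$ of the image of $K_{|\ell}$ in $T_{\PP^m|\ell}$ has no non-zero section vanishing at $o$. That is,
\begin{equation}\label{nopos}
K_\ell\ \text{has no direct summand of positive degree.}
\end{equation}
Note that (\ref{nopos}) holds for every leaf, whatever the degree of $K$.

The degree of $K_\ell$ equals $\deg K$ plus the number of zeros on $\ell$ of the map $\det K\to\bigwedge^sT_{\PP^m}$. If $\deg K\geq0$, then (\ref{nopos}) shows that $\deg K=0$ and that this map does not vanish at $o$. Hence $K$ is a subbundle with $c_1(K)=0$.

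We exclude this by a Chern class argument of the kind used by Tango \cite{Tg}. Consider the polynomial
$$
(1-t)\,c_t\big(K(-1)\big)\,c_t\big((T_{\PP^m}/K)(-1)\big).
$$
It has degree at most $m+1$ and vanishes at $t=1$. By the Euler sequence, it is congruent to $1$ modulo $t^{m+1}$. So it equals $1-t^{m+1}$. Thus $c_t(K(-1))=\prod_{k=1}^s(1-\zeta_kt)$ for some roots of unity $\zeta_k\neq1$. But $c_1(K(-1))=-s$ means that $\sum\zeta_k=s$, which is impossible.

\medskip

{\it Step 4. The leaf through a general point is an embedding with trivial normal bundle.}

Let $\mathcal{H}\subset\Hom(\PP^m,X)$ be the reduced scheme of leaves. By ($\ddagger$), $\PGL_{m+1}$ acts on $\mathcal{H}$ with trivial stabilizer group schemes. The quotient is a reduced algebraic space of finite type. Choose a component whose leaves dominate $X$, and in it a dense open subset $T$ which is a smooth variety. Let $\cP\to T$ be the associated $\PP^m$-fibration and $\varphi:\cP\to X$ the evaluation. By Step 2, $\varphi$ is quasi-finite and generically injective.

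We claim that $F:=\ker d\varphi$ is zero. This is clear in characteristic zero, so let the characteristic be $p>0$. Let $P$ be the fiber over a general point $t\in T$, put $f:=\varphi_{|P}$, and let $\ell\subset P$ be a general line. This line avoids any prescribed subset of codimension at least $2$ in $\cP$. The normal bundle of $P$ is trivial, so a positive summand of $F_{|\ell}$ would lie in $\ker df$. By (\ref{nopos}), there is none.

We compare canonical classes by factoring $\varphi$ into quotients by foliations; for related comparisons under inseparable base change, see \cite{Ta} and \cite{JW}. Write $k(X)\subset k(\cP)$ for the function fields, and put
$$
L_i:=k(X)\cdot k(\cP)^{p^i}.
$$
Let $\cP_i$ be the normal variety with the same topological space as $\cP$ and with structure sheaf $\OO_{\cP}\cap L_i$. We get finite morphisms $\varphi_i:\cP_{i-1}\to\cP_i$, with $\cP_0=\cP$. For large $i$ we have $L_i=k(X)$, and then $\cP_i\to X$ is an open immersion by Zariski's main theorem.

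The morphism $\varphi_i$ is the quotient by the sheaf $F_i\subset T_{\cP_{i-1}}$ of derivations killing $k(X)$; in particular $F_1=F$. Outside a subset of codimension at least $2$, all $\cP_i$ are smooth and all $F_i$ are subbundles. There we have Ekedahl's exact sequence (\cite{Ek})
$$
0\to F_i\to T_{\cP_{i-1}}\to\varphi_i^*T_{\cP_i}\to\Fr^*F_i\to0,
$$
where $\Fr$ is the absolute Frobenius. Taking determinants and pulling back to $\ell$, we obtain
\begin{equation}\label{tower}
-\varphi^*K_X\cdot\ell=-K_{\cP}\cdot\ell+(p-1)\sum_i\deg F_{i|\ell}.
\end{equation}

At the generic point, the image of $T_{\cP_{i-1}}$ consists of derivations $L_i\to L_{i-1}$ which kill $L_{i-1}^p$, while $\varphi_i^*F_{i+1}$ consists of those which kill $k(X)$. These two fields generate $L_i$. So the composite $\varphi_i^*F_{i+1}\to\Fr^*F_i$ is injective. By induction, no $F_{i|\ell}$ has a positive summand. Both canonical degrees in (\ref{tower}) equal $m+1$. Hence $\deg F_{|\ell}=0$, and $F_{|\ell}$ is trivial.

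The restriction of $\ker df$ to $\ell$ is the kernel of the map of trivial bundles
$$
F_{|\ell}\to T_{T,t}\otimes\OO_\ell .
$$
So it is trivial, and Step 3 gives $\ker df=0$. The displayed map is therefore injective, and its image is constant along $\ell$.

Suppose that $F\neq0$. Fix a general $o\in P$ and a non-zero vector $w\in T_{T,t}$ in the image of $F_o$. Represent $w$ by a first order deformation $\dot f\in H^0(P,f^*T_X)$. Letting $\ell$ vary among the lines through $o$, we see that $\dot f$ lies in the image of $df$ at a general point of $P$. So $\dot f=df(v)$ for a unique rational vector field $v$ on $P$. Moreover, $v$ is regular along a general line through $o$. It has therefore no polar divisor, and is regular. This says that $\dot f$ is tangent to the orbit of $\PGL_{m+1}$, so $w=0$, a contradiction.

Thus $F=0$. Then $\varphi$ is birational and quasi-finite, hence an open immersion.

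\medskip

{\it Step 5. Every leaf is an embedding with trivial normal bundle.}

For general $z$, Steps 1 and 4 show that the minimal curves through $z$ are the lines of an embedded $\PP^m$ with trivial normal bundle. They are free, so $U_z\simeq\PP^{m-1}$ and $\psi^{m-1}\cdot[U_z]=1$. By flatness, this degree is $1$ for every $z$. Together with Step 2, this shows that every $U_z$ is irreducible and generically reduced. So all leaves are injective. Also, $e$ is smooth at a general point of every fiber, which means that a general minimal curve through any given point is free.

Let $f$ be a leaf, $o\in\PP^m$ any point, and $\ell$ a general line through $o$. The bundle $f^*T_{X|\ell}$ is nef of degree $m+1$, so all its subsheaves have degree at most $m+1$. Since $T_{\PP^m|\ell}$ also has degree $m+1$, the sheaf $\ker df$ has non-negative degree. By Step 3 it is zero. The same bound then shows that $T_{\PP^m|\ell}$ is saturated in $f^*T_{X|\ell}$. Thus $df$ is injective at $o$, and $f$ is a closed embedding.

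In particular all minimal curves are embedded, so their tangent directions define a morphism from $U_z$ to the projective space of lines in $T_{X,z}$. Its composite with $\nu_o$ is a linear embedding, so $\nu_o$ is a closed embedding. The scheme $U_z$ is reduced, because it is Cohen--Macaulay and generically reduced. Hence $U_z\simeq\PP^{m-1}$, the morphism $e$ is smooth, and all minimal curves are free. The normal bundle of a leaf is then nef of degree zero on every line. So it is trivial on every line, and hence trivial.

\medskip

The images of the leaves now form a smooth open subscheme $Z$ of the Hilbert scheme of $X$. The universal family maps to $X$ by an \'etale morphism, since the normal bundles are trivial. This morphism is bijective by Steps 1 and 2, so it is an isomorphism. We obtain $\pi:X\to Z$. The quasi-projective variety $Z$ is the image of $X$, so it is projective.
\end{proof}

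The hypothesis that the rays are of fiber type entered only through Lemma \ref{chain}, which gave (\ref{bound}) and the shape of the cone of curves. It cannot be dropped, even for Fano varieties.

\medskip

{\bf Example.} Let $X$ be the blow-up of a smooth complex quadric of dimension $4$ at two general points. It is a Fano manifold (\cite{BCW}). The lines in the two exceptional divisors span independent extremal rays of length $3$. So $\sum(\ell(R_i)-1)=4=\dim X$, although $X$ is not a product of projective spaces.

\section{Related results}\label{related}

Theorem \ref{main} can be restated for families of curves, as in \cite{Oc}.

\begin{prop}\label{families}
Let $W_1,\dots,W_r$ be unsplit covering families of rational curves on a smooth projective $n$-fold $X$, in any characteristic. Assume that their classes are linearly independent, and that no rational curve has class $c[W_i]$ with $0<c<1$. Put $m_i:=-K_X\cdot W_i-1$. If $\sum m_i=n$, then $X\simeq\PP^{m_1}\times\dots\times\PP^{m_r}$.
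\end{prop}

\begin{proof}
Lemma \ref{chain}(a), applied to a member of $W_i$ and to the other families, gives $m_i\geq1$. By Lemma \ref{chain}(b), each $\R^+[W_i]$ is an extremal ray. It is of fiber type and has length $m_i+1$, so Theorem \ref{main} applies.
\end{proof}

Over $\C$, Occhetta does not need the condition on the classes $c[W_i]$. We use it to describe the degenerate conics in Lemma \ref{plane}, and we do not know whether it can be omitted in characteristic $p$. It holds automatically when the degree of $W_i$ is the pseudoindex.

For a smooth Fano $n$-fold with Picard number $\rho$ and pseudoindex $\iota$, the generalized Mukai conjecture of \cite{BCDD} asserts that $\rho(\iota-1)\leq n$, with equality only for $(\PP^{\iota-1})^\rho$. This is proved in characteristic zero in \cite{OAI}. We do not settle the equality case for all Fano varieties in characteristic $p$, but we obtain it for three classes.

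\begin{theo}\label{mukai}
Let $X$ be a smooth Fano variety of dimension $n>0$, in any characteristic, such that $\rho(\iota-1)\geq n$. Assume one of the following:
\begin{itemize}
\item[(1)] $N_1(X)$ is spanned by extremal rays of fiber type (for instance, $T_X$ is nef);
\item[(2)] $\rho\leq2$;
\item[(3)] $X$ has a smooth projective lifting to characteristic zero.
\end{itemize}
Then $X\simeq(\PP^{\iota-1})^{\rho}$.
\end{theo}

\begin{proof}
Every extremal ray has length at least $\iota$, so case (1) follows from Theorem \ref{main}. We reduce the other cases to it.

By Mori's theorem, $X$ has a covering family $W$ of degree at most $n+1$ (\cite{Ko}, V.1.6). If $\rho=1$, then (1) holds. If $\rho=2$, then $n+1<2\iota$, so $W$ is unsplit. Suppose that some extremal ray $R$ is not of fiber type. Its minimal curves do not cover $X$. So those through a suitable point sweep out a subvariety $Y$ with $\NE(Y,X)=R$ and $\dim Y\geq\iota$ (\cite{Ko}, IV.2.6). Since $[W]\notin R$, Lemma \ref{chain}(a) gives $2\iota-1\leq n$, a contradiction. So (1) holds again.

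In case (3), let $X'$ be the geometric generic fiber of the lifting. It is Fano, and its pseudoindex is at least $\iota$. We have
$$
\rho(X')\leq\rho(X)\leq b_2(X)=b_2(X')=\rho(X'),
$$
so specialization identifies $N_1(X')$ with $N_1(X)$. By \cite{OAI}, $X'\simeq(\PP^{\iota-1})^\rho$. The lines of its factors have degree $\iota$, so they specialize to irreducible rational curves. This gives $\rho$ unsplit covering families on $X$ with independent classes. By Lemma \ref{chain}(b) these classes span extremal rays, and (1) holds.
\end{proof}

\end{document}
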